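\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{{\sc Lemma}}[section]
\newtheorem{corollary}[lemma]{{\sc Corollary}}
\newtheorem{proposition}[lemma]{{\sc Proposition}}
\newtheorem{theorem}[lemma]{{\sc Theorem}}
\newtheorem{conjecture}[lemma]{{\sc Conjecture}}
\numberwithin{equation}{section}
\def\BA{{\mathbb A}}\def\BC{{\mathbb C}}\def\BF{{\mathbb F}}
\def\BK{{\mathbb K}}\def\BZ{{\mathbb Z}}
\def\CC{{\mathcal C}}\def\CE{{\mathcal E}}\def\CI{{\mathcal I}}
\def\CM{{\mathcal M}}\def\CR{{\mathcal R}}
\def\Gg{{\mathfrak g}}\def\Gp{{\mathfrak p}}
\def\HH{{\mathsf H}}\def\FB{F^{\leq0}}\def\tA{{\tilde A}}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Inj}{Inj}
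\DeclareMathOperator{\Ker}{Ker}\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Tor}{Tor}\DeclareMathOperator{\tr}{tr}

\title{The Beilinson-Bernstein correspondence for quantized enveloping algebras at an arbitrary parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We study twisted differential operators on the quantized flag manifold over any field, for any non-zero value of $q$ and any twist $t$. They have no higher cohomology, and their global sections form the expected central quotient of the quantized enveloping algebra. The derived global section functor is an equivalence if and only if $t$ is regular. The global section functor itself is an equivalence if and only if $t$ is regular and dominant. At roots of unity this proves conjectures of Tanisaki, which were known in type $A$ and, in part, for prime power order.
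\end{abstract}

\setcounter{section}{-1}
\section{Introduction}
Let $\Gg$ be a complex semisimple Lie algebra with weight lattice $\Lambda$, dominant weights $\Lambda^+$, positive roots $\Delta^+$ and Weyl group $W$, and let $2\rho$ be the sum of the positive roots. We normalize the invariant form by $(\alpha,\alpha)=2$ for short roots, choose a positive integer $\ell_0$ with $\ell_0(\Lambda,\Lambda)\subset\BZ$, and put $\BA=\BZ[q^{\pm1/\ell_0}]$. Let $\BF$ be the fraction field of $\BA$. Throughout the paper $\BK$ is an \emph{arbitrary} field with a ring homomorphism $\BA\to\BK$, written $q^a\mapsto\zeta^a$.

Let $U=\BK\otimes_\BA U_\BA$ be the simply-connected quantized enveloping algebra without divided powers (see \S\ref{ss:forms}). Let $A=\bigoplus_{\lambda\in\Lambda^+}A(\lambda)$ be the homogeneous coordinate algebra of the quantized flag manifold. A graded $A$-module is \emph{torsion} if each of its elements is killed by $A(\lambda)$ for all sufficiently dominant $\lambda$. Following Lunts and Rosenberg \cite{LR}, the category $\CM(A)$ of quasi-coherent sheaves is the quotient of the category of $\Lambda$-graded left $A$-modules by the torsion modules. We write $\omega^*$ for the quotient functor and $\omega_*$ for its right adjoint, and we put $\Gamma(N)=(\omega_*N)(0)$ and $H^j=R^j\Gamma$.

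We use the differential operators of Tanisaki \cite{T0,T2}. Let $D_\BA\subset\End_\BF(A_\BF)$ be the $\BA$-algebra generated by the left multiplications $\ell_\varphi$ ($\varphi\in A_\BA$), the actions $\partial_u$ ($u\in U_\BA$), and the operators $\sigma_\mu$ ($\mu\in\Lambda$) which act on $A_\BF(\xi)$ by $q^{(\mu,\xi)}$. Put $D=\BK\otimes_\BA D_\BA$.

A \emph{twist} is a homomorphism $t:\Lambda\to\BK^\times$. For instance, $\lambda\in\Lambda$ gives the twist $\zeta^\lambda:\mu\mapsto\zeta^{(\lambda,\mu)}$. Let $\CM_t(D)$ be the category of graded $D$-modules on whose part of degree $\xi$ each $\sigma_\mu$ acts by $t(\mu)\zeta^{(\mu,\xi)}$, taken modulo torsion. Set
\[
D_t=D\Big/\sum_\mu D(\sigma_\mu-t(\mu)),\qquad U_t=U\otimes_Z\BK_t .
\]
Here $Z$ is the Harish-Chandra center, and it acts on $\BK_t=\BK$ as it does on the Verma module with highest weight $t$. Taking global sections gives a functor
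\[
\Gamma_t:\CM_t(D)\to\Mod(U_t).
\]
To $t$ we attach the character $\tau$ of $\Lambda$ defined by $\tau(\mu)=t(2\mu)\zeta^{2(\rho,\mu)}$. We call $t$ \emph{regular} if the stabilizer of $\tau$ in $W$ is trivial. We call $t$ \emph{dominant} if
\[
\tau(\alpha)\,\zeta^{n(\alpha,\alpha)}\neq1\qquad(\alpha\in\Delta^+,\ n\in\BZ_{>0}).
\]
If $\zeta$ is not a root of unity, then $\zeta^\lambda$ is dominant exactly when $\lambda+\rho\in\Lambda^+$, and it is regular and dominant exactly when $\lambda\in\Lambda^+$. Our starting point is the following analogue of the theorem of Beilinson and Bernstein \cite{BB}.

\begin{theorem}[Tanisaki \cite{T0}]\label{thm:old}
Let $\BK=\BF$ and $t=q^\lambda$ with $\lambda+\rho\in\Lambda^+$. Then $\Gamma_t$ is exact and $\Gamma(\omega^*D_t)\simeq U_t$. If $\lambda\in\Lambda^+$, then $\Gamma_t$ is an equivalence.
\end{theorem}

At roots of unity one expects a derived equivalence, as in the work of Bezrukavnikov, Mirkovi\'c and Rumynin \cite{BMR} in positive characteristic.

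\begin{conjecture}[Tanisaki \cite{T2}]\label{conj}
Let $\Gg$ be simple and $\BK=\BC$. Let $\zeta^{1/\ell_0}$ be a root of unity whose order is odd, larger than the Coxeter number, prime to the index $\ell_0$ of the root lattice in $\Lambda$, and prime to $3$ in the exceptional types. Then $R\Gamma(\omega^*D)\simeq U\otimes_Z\BC[\Lambda]$. For regular $t$, the functor $R\Gamma_t$ is an equivalence between the bounded derived categories of coherent and of finitely generated modules.
\end{conjecture}

Backelin and Kremnizer studied the variant in which $U$ is replaced by its ad-finite part. They treated generic $q$ in \cite{BK1}, and roots of unity under conditions on the order in \cite{BK2,BK3}; see \cite{T2} for a comparison. Tanisaki proved a weak form of Conjecture \ref{conj} when the order is a prime power \cite{T3}, and the conjecture itself in type $A$ \cite{T5}. Localization for general $q\in\BC^\times$ is named as a goal in the recent papers \cite{LTV,Vu}.

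Our main result imposes no condition on $\Gg$, $\BK$, $\zeta$ or $t$.

\begin{theorem}\label{thm:main}
\begin{itemize}
\item[\rm(i)] The canonical maps $U\otimes_Z\BK[\Lambda]\to R\Gamma(\omega^*D)$ and $U_t\to R\Gamma(\omega^*D_t)$ are isomorphisms.
\item[\rm(ii)] $R\Gamma_t:\mathbf D^b(\CM_t(D))\to\mathbf D^b(\Mod(U_t))$ is an equivalence if and only if $t$ is regular. In that case it is also an equivalence of the unbounded derived categories, and bounded complexes with coherent cohomology correspond to those with finitely generated cohomology.
\item[\rm(iii)] If $t$ is dominant, then $\Gamma_t$ is exact.
\item[\rm(iv)] $\Gamma_t$ is an equivalence if and only if $t$ is regular and dominant.
\end{itemize}
\end{theorem}

Part (i) rests on the computation of one induced module. Let $F$, $\FB$ and $F^0$ be the quantized coordinate algebras of the group, of its negative Borel subgroup and of its maximal torus. The subscript $\ad$ indicates the adjoint action, and $\Ind$ denotes induction from the Borel subgroup.

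\begin{theorem}\label{thm:ind}
The canonical map $F^0\otimes_ZF_{\ad}\to R\Ind(\FB_{\ad})$ is an isomorphism.
\end{theorem}

\begin{corollary}
Conjecture \ref{conj} is true.
\end{corollary}

At roots of unity, Theorem \ref{thm:ind} is the stronger conjecture of \cite{T2,T5}. Tanisaki explains in \cite{T5} that it removes the prime power hypothesis from his proof \cite{T4} of Lusztig's multiplicity formula for non-restricted modules. We do not repeat that deduction.

Let us describe the proofs and their sources. We filter $\FB$ by tensor products $Q(-\mu)\otimes P(\mu)$, as van der Kallen \cite{vdK} did for $q=1$; compare also Woodcock \cite{W}. The main new step is to compute the derived induced module of each piece. It turns out to be a single piece $A(\kappa^*)\otimes A(\kappa)$ of the good filtration of $F$, and the pieces on the two sides are matched by Steinberg's basis \cite{St}. The idea of combining the modules $P$ and $Q$ with this basis comes from Samokhin and van der Kallen \cite{SvdK}. The passage from Theorem \ref{thm:ind} to Theorem \ref{thm:main} (i) follows the plan of \cite{T2}, and we use the description of sheaves as Hopf modules from \cite{BK1}.

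For (ii) and (iii) we tensor with finite-dimensional modules, as in \cite{BB,LR,T0}. For general $\zeta$ and $t$, central characters do not separate the subquotients that arise. In (ii) we separate them by other homomorphisms, obtained from an integral form of the refined PRV theorem \cite{Ku,Li}. In (iii) we locate the poles of the generic splitting.

We do not consider the larger ring of differential operators of \cite{LR}. For the projective line, Iyer and McCune \cite{IM} showed that $U$ does not surject onto its global sections.

We write $\Delta(u)=\sum u_{(0)}\otimes u_{(1)}$ for comultiplications, $\epsilon$ for counits and $S$ for antipodes. A weight is \emph{large} if it lies in a suitable translate of $\Lambda^+$ inside $\Lambda^+$. We put $|\mu|=(\mu,\mu)^{1/2}$ and $\lambda^*=-w_0\lambda$, where $w_0$ is the longest element of $W$. The monoid generated by the simple roots $\alpha_i$ ($i\in I$) is $Q^+$, and the fundamental weights are $\varpi_i$.

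\section{Quantum groups}
\subsection{Integral forms}\label{ss:forms}
Let $U_\BF$ be the quantized enveloping algebra of \cite{T0}, with generators $k_\lambda$ ($\lambda\in\Lambda$) and $e_i,f_i$ ($i\in I$), and with
\[
\Delta(e_i)=e_i\otimes1+k_{\alpha_i}\otimes e_i,\qquad
\Delta(f_i)=f_i\otimes k_{-\alpha_i}+1\otimes f_i .
\]
Let $U^L_\BA$ be Lusztig's divided power form. Let $U^\pm_\BA\subset U_\BF^\pm$ be the lattice dual to $U_\BA^{L,\mp}$ under the Drinfeld pairing. It has a PBW basis in the root vectors multiplied by $q^{(\beta,\beta)/2}-q^{-(\beta,\beta)/2}$. Then
\[
U_\BA=U^-_\BA\otimes\Big(\bigoplus_\lambda\BA k_\lambda\Big)\otimes U_\BA^+
\]
is a Hopf subalgebra of $U_\BA^L$, the form of De Concini and Procesi \cite{DP}. Dropping the subscript $\BA$ always means base change to $\BK$. If $\zeta^{2d}\ne1$ for $1\le d\le\max_i(\alpha_i,\alpha_i)/2$, then $U$ is the De Concini-Kac algebra \cite{DK}. In particular our $U$ and $D$ agree with those of \cite{T0} and \cite{T2} in the cases treated there.

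\subsection{Representations and coordinate algebras}
A \emph{$G$-module} is a locally finite weight module over $U^L$, graded by $\Lambda$. We define $B$-modules and $P_i$-modules in the same way, using the \emph{negative} Borel subalgebra and the minimal parabolic subalgebras containing it. The projector onto the weight $\mu$ is $1_\mu$. The one-dimensional $B$-module of weight $\mu$ is $\BK_\mu$, and its character is $\chi_\mu$. Duals are made into left modules by means of $S$.

The Hopf algebras $F$ and $\FB$ are spanned by the matrix coefficients of $G$-modules and of $B$-modules respectively, and $F^0=\bigoplus\BK\chi_\mu\subset\FB$. Both $F$ and $\FB$ are bimodules by $(u_1fu_2)(u)=f(u_2uu_1)$. We call $f\mapsto fS(u)$ the \emph{first action} and $f\mapsto uf$ the \emph{second action}. Under the coefficient map $X^*\otimes X\to F$ they correspond to the actions on the first and second factors. The adjoint action is the diagonal one, $\ad(u)f=\sum u_{(1)}fS(u_{(0)})$.

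Restriction from $G$ to $B$ has the right adjoint
\[
\Ind X=\{s\in X\otimes F\mid s(yu)=ys(u)\ \ (y\in U^{L,\le0},\ u\in U^L)\},
\]
and $A(\lambda)=\Ind\BK_\lambda\subset F$. For $\lambda\in\Lambda^+$ we have $A(\lambda^*)\simeq V(\lambda)^*$, where $V(\lambda)$ is the Weyl module. The canonical map $\jmath:V(\lambda)\to A(\lambda)$ is bijective on the extremal weight spaces, that is, those of weight $\mu\in W\lambda$. We denote a generator of such a space by $v_\mu$. All the other weights are shorter than $\lambda$.

The following facts are standard and hold over $\BA$ as well as over $\BK$; see \cite[Chapters 27 and 29]{L} and \cite{L2}.
\begin{itemize}
\item[(F1)] For $\gamma\in Q^+$ and large $\lambda$, the map $U^{L,-}_{-\gamma}\to V(\lambda)_{\lambda-\gamma}$ is bijective. Hence a vector of weight $\eta$ in a $B$-module $X$ is, for large $\lambda$, the image of $1\otimes v_\lambda$ under a homomorphism $\BK_{\eta-\lambda}\otimes V(\lambda)\to X$. Hence also the restriction $F\to\FB$, $f\mapsto\bar f$, is surjective.
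\item[(F2)] $\Ext^1_G(V(\lambda),A(\mu))=0$. The module $A(\lambda)\otimes A(\mu)$ has a filtration by modules $A(\kappa)$, and $A(\lambda)A(\mu)=A(\lambda+\mu)$.
\item[(F3)] Let $\Pi\subset\Lambda^+$ be finite and closed downwards in the dominance order. Let $F_\Pi$ be spanned by the coefficients of the $G$-modules with weights in $W\Pi$. If $\kappa\in\Pi$ is maximal, then $F_\Pi/F_{\Pi\setminus\{\kappa\}}\simeq A(\kappa^*)\otimes A(\kappa)$, compatibly with both actions.
\end{itemize}
We write $F_{\le\kappa}$ for $F_\Pi$ with $\Pi=\Lambda^+\cap(\kappa-Q^+)$.

\begin{lemma}\label{lem:inj}
Multiplication on either side by a non-zero highest or lowest weight vector of $A(\mu)$ is injective on $A(\lambda)$.
\end{lemma}
\begin{proof}
Up to a character, this map is a homomorphism for the corresponding Borel subalgebra. The socle of $A(\lambda)$ for that subalgebra is its highest, respectively lowest, weight space. The map is non-zero on it because $A(\lambda)A(\mu)=A(\mu)A(\lambda)=A(\lambda+\mu)$.
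\end{proof}

\subsection{Induction functors}
Let $\Ind_i$ denote induction from $B$ to $P_i$. The derived induction functors are transitive, commute with direct limits, and satisfy the tensor identity on either side. We use two more facts, both valid for every $\BK$ and $\zeta$ \cite{APW,RH,W}.
\begin{itemize}
\item[(F4)] $R^j\Ind_i=0$ for $j>1$. If $(\eta,\alpha_i)\ge0$, then $R\Ind_i\BK_\eta$ lies in degree $0$ and has the weights $\eta,\eta-\alpha_i,\dots,s_i\eta$. Otherwise it lies in degree $1$ and has the weights of $\eta+\BZ\alpha_i$ strictly between $\eta$ and $s_i\eta$. All multiplicities are one.
\item[(F5)] (Kempf vanishing) $R\Ind\BK_\lambda=A(\lambda)$ for $\lambda\in\Lambda^+$.
\end{itemize}
The injective hull of $\BK_\mu$ is $\Inj(\mu)=\{f\in\FB\mid f(1_\mu y)=f(y)\}$, with the second action. Its weights lie in $\mu+Q^+$, and $\mu$ occurs once. A minimal injective resolution therefore gives
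\begin{equation}\label{eq:Bcoh}
H^j(B,\BK_\eta)\ne0\ \Longrightarrow\ -\eta\in Q^+,\text{ and }\eta\ne0\text{ if }j>0 .
\end{equation}

\subsection{Universal $R$-matrices and the center}
Take dual weight bases $\{x_r\}$ of $U_\BA^+$ and $\{y_r\}$ of $U^{L,-}_\BA$. The universal $R$-matrix acts on vectors of weights $\lambda$ and $\mu$ by
\[
\CR(v\otimes v')=q^{-(\lambda,\mu)}\sum_r x_rv\otimes y_rv' .
\]
Its composite $\CR^\vee$ with the flip is a braiding, and $\CR^{-1}=(S\otimes\id)\CR$. For $f\in F_\BA$ put
\[
l^-(f)=(f\otimes\id)(\CR^{-1}),\quad l^+(f)=(\id\otimes f)(\CR^{-1}),\quad
\iota(f)=\sum l^-(f_{(0)})\,l^+(f_{(1)}).
\]
The map $\iota$ is the usual identification of $F_{\ad}$ with the ad-finite part of the enveloping algebra; see \cite{J}. It intertwines the adjoint action on $F_\BA$ with the action $\ad(u)(u')=\sum u_{(0)}u'S(u_{(1)})$. The hexagon identities give
\begin{equation}\label{eq:iota}
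\iota(fg)=\sum l^-(g_{(0)})\iota(f)l^+(g_{(1)}),\quad
\Delta\iota(f)=\sum l^-(f_{(0)})l^+(f_{(2)})\otimes\iota(f_{(1)}).
\end{equation}
By the formula for $\CR$, the element $\iota(f)$ lies in
\begin{equation}\label{eq:even}
U_\BA^{\rm ev}=\bigoplus_{\mu\in\Lambda,\ \delta,\beta\in Q^+}U^-_{\BA,-\delta}\,k_{\delta+2\mu}\,U^+_{\BA,\beta}.
\end{equation}
More precisely, $l^-$ and $l^+$ identify the summand $(\mu,\delta,\beta)$ with the $\BA$-module of bilinear forms on $U^{L,+}_{\BA,\delta}\times U^{L,-}_{\BA,-\beta}$. The component of $\iota(f)$ in this summand is the form $(x,y)\mapsto f(x1_\mu y)$. In particular $\iota$ is injective. Put $U^f_\BA=\iota(F_\BA)$.

\begin{lemma}\label{lem:U}
We have $U_\BA=\bigoplus_{a\in\Lambda/2\Lambda}\bigcup_{\nu\in a}U^f_\BA k_\nu$, and the unions are directed.
\end{lemma}
\begin{proof}
Let $\lambda\in\Lambda^+$, and let $g$ be the diagonal coefficient of a lowest weight vector of weight $-\lambda$. Then $\iota(fg)=k_{-\lambda}\iota(f)k_{-\lambda}$. Hence $U_\BA^fk_{-2\lambda}\subset U^f_\BA$, and the unions are directed.

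It remains to show that $\bigcup_{\nu\in2\Lambda}U^f_\BA k_\nu$ contains each summand of \eqref{eq:even}. We use induction on $\beta$. For given $\delta$ and $\beta$ it is enough to treat one value of $\mu$, and we take $\mu=w_0\kappa$ with $\kappa$ large. By (F3) and the dual of (F1), every bilinear form on $U^{L,+}_{\BA,\delta}\times U^{L,-}_{\BA,-\beta}$ equals $f(x1_\mu y)$ for some $f\in F_{\BA,\le\kappa}$ which is a weight vector for both actions. The other components of $\iota(f)$ have larger $\mu$, hence smaller $\beta$.
\end{proof}

For a finite-dimensional $G$-module $V$ define $\tr_V\in F$ by $\tr_V(u)={\rm Tr}(uk_{2\rho},V)$. These elements span a subalgebra $Z$ of $F$. We have
\[
\overline{\tr_V}=\sum_\mu\dim V_\mu\,\zeta^{2(\rho,\mu)}\chi_\mu .
\]
Thus restriction identifies $Z$ with the invariants in $F^0$ of the action of $W$ which permutes the elements $\zeta^{2(\rho,\mu)}\chi_\mu$. Since $\tr_V$ is ad-invariant, $\iota(\tr_V)$ is central, and $\iota(zf)=\iota(z)\iota(f)$ for $z\in Z$ by \eqref{eq:iota}. The Harish-Chandra projection of $\iota(\tr_V)$ is $\sum\dim V_\mu\,\zeta^{2(\rho,\mu)}k_{2\mu}$. In this way we also regard $Z$ as the Harish-Chandra center of $U$. Two twists give the same character of $Z$ exactly when their characters $\tau$ are $W$-conjugate.

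Left multiplication by $Z$ on $F$, and by $F^0$ on $\FB$, commutes with the adjoint action. The map in Theorem \ref{thm:ind} is adjoint to the $B$-homomorphism $\chi_\mu\otimes f\mapsto\chi_\mu\bar f$.

\subsection{Extremal vectors in tensor products}
The next lemma is used only in \S\ref{ss:Verma}. It is an integral form of the refined PRV theorem of Kumar \cite{Ku}. The folding of paths in its proof goes back to Littelmann \cite{Li}.

\begin{lemma}\label{lem:PRV}
Let $\lambda,\nu\in\Lambda^+$ and $\eta_0=w_0\nu$. Let $\mu_1,\dots,\mu_m\in W\lambda$ lie in distinct orbits of the stabilizer $W_{\eta_0}$. For a $G$-homomorphism
\[
\psi:V_\BA(\lambda)\otimes V_\BA(\nu)\to A_\BA(\lambda)\otimes A_\BA(\nu)
\]
let $\psi_a$ be the coefficient of $v_{\mu_a}\otimes v_{\eta_0}$ in $\psi(v_{\mu_a}\otimes v_{\eta_0})$. Then the map $\psi\mapsto(\psi_a)\in\BA^m$ is surjective.
\end{lemma}
\begin{proof}
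We work over $\BA$. Regard $\psi$ as an invariant pairing between $Y'=V(\nu^*)\otimes V(\lambda^*)$ and $Y=V(\lambda)\otimes V(\nu)$. Up to a unit, $\psi_a$ is its value on $y'_a=v_{\nu^*}\otimes v_{-\mu_a}$ and $y_a=v_{\mu_a}\otimes v_{\eta_0}$. Put $r_a=|\mu_a+\eta_0|$. We claim the following for $(Y,y_a)$, and likewise for $(Y',y_a')$.
\begin{itemize}
\item[$(*)$] There is a filtration $Y^{\ge r}$ such that $Y^{\ge r}/Y^{>r}$ is a direct sum of Weyl modules with highest weights of length $r$. Each $y_a$ lies in $Y^{\ge r_a}$, and its image generates an extremal weight space of one summand. Distinct $a$ give distinct summands.
\end{itemize}
The Chevalley involution carries $(Y,y_a)$ to $(Y',y'_a)$. Up to units, $\CR^\vee$ carries $(Y',y'_a)$ to $Y''=V(\lambda^*)\otimes V(\nu^*)$ with the vectors $y''_a=v_{-\mu_a}\otimes v_{\nu^*}$. So it is enough to prove $(*)$ for $Y''$.

The quasi-$R$-matrix of \cite{L} fixes $y_a''$. Hence $y''_a$ belongs to the canonical basis of $Y''$ \cite[27.3.2]{L}. By \cite[27.1--27.2]{L} there is a filtration of the required kind which is compatible with this basis, and its summands correspond to the connected components of the crystal.

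In the path model of the crystal \cite{Li,Kas2}, $y_a''$ is the path $\pi_a$ which goes straight from $0$ to $\nu^*$ and then straight to $\nu^*-\mu_a$. (In the convention of \cite{L} the second tensor factor is traversed first.) Suppose that a path in this crystal is dominant up to the time $s_0$, leaves the dominant chamber at $s_0$ through the wall of $\alpha_i$, and is straight afterwards. Then the highest non-zero power of the root operator $\tilde e_i$ applies $s_i$ to the part after $s_0$. The new path is either dominant or again of this kind, and its weight is higher. So the highest path in the component of $\pi_a$ is obtained by moving each point of $\pi_a$ to its dominant $W$-conjugate. Its endpoint has length $r_a$. Its direction just after the first segment lies in $-W_{\eta_0}\mu_a$, and so determines $a$. This proves $(*)$.

Fix $a$ and put $r=r_a$. The summands containing $y'_a$ and $y_a$ have the form $V(\kappa^*)$ and $V(\kappa)$, and their canonical pairing is a unit on $(y'_a,y_a)$. Extend this pairing by zero to the other summands with highest weights of length $r$. By the $\Ext^1$-vanishing in (F2) it extends further to $Y'/Y'^{>r}\times Y/Y^{>r}$. We obtain a $\psi$ such that $\psi_a$ is a unit and $\psi_b=0$ whenever $b\ne a$ and $r_b\ge r_a$. The lemma follows by triangularity.
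\end{proof}

\section{The induced module}
\subsection{Demazure modules}
Let $\lambda\in\Lambda^+$, and let $\Omega\subset W$ be closed downwards in the Bruhat order. Let $K_\Omega(\lambda)$ be the largest $B$-submodule of $A(\lambda)$ with no weight in $\Omega\lambda$, and put $P_\Omega(\lambda)=A(\lambda)/K_\Omega(\lambda)$. Up to the Chevalley involution, $P_\Omega(\lambda)$ is dual to the sum of the Demazure modules $U^{L,+}v_{w\lambda}\subset V(\lambda)$ for $w\in\Omega$.

We need the following facts about Demazure crystals. They are due to Kashiwara \cite{Kas1} and Littelmann \cite{Li}; see \cite[\S3]{RH} for the version over $\BA$.
\begin{itemize}
\item[(F6)] To each element $b$ of the dual canonical basis of $A_\BA(\lambda)$ is attached its initial direction ${\rm in}(b)\in W$. If $b$ has the extremal weight $\mu$, then ${\rm in}(b)$ is the shortest $w$ with $w\lambda=\mu$. For every $\BK$, the module $K_\Omega(\lambda)$ is spanned by the $b$ with ${\rm in}(b)\notin\Omega$. The $i$-th Demazure operator sends $\ch P_\Omega(\lambda)$ to $\ch P_{\Omega\cup s_i\Omega}(\lambda)$.
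\end{itemize}
The last assertion follows from the string property of Demazure crystals, which passes to unions. Let $\HH_i$ denote $R\Ind_i$ followed by restriction to $B$.

\begin{lemma}\label{lem:Dem}
We have $\HH_iP_\Omega(\lambda)=P_{\Omega\cup s_i\Omega}(\lambda)$ as quotients of $\HH_iA(\lambda)=A(\lambda)$.
\end{lemma}
\begin{proof}
The functor $R^1\Ind_i$ is right exact and kills $A(\lambda)$, so it kills $P_\Omega(\lambda)$. By (F4) and (F6), the modules $\Ind_iP_\Omega(\lambda)$ and $P_{\Omega\cup s_i\Omega}(\lambda)$ then have the same dimension. The kernel of $A(\lambda)\to\Ind_iP_\Omega(\lambda)$ is a $P_i$-submodule of $K_\Omega(\lambda)$. Its set of weights is $s_i$-stable, so it lies in $K_{\Omega\cup s_i\Omega}(\lambda)$. By dimension the kernel equals $K_{\Omega\cup s_i\Omega}(\lambda)$, and the map is surjective.
\end{proof}

Let $w_0=s_{i_1}\cdots s_{i_n}$ be reduced. The natural map
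\begin{equation}\label{eq:w0}
R\Ind X\to\HH_{i_1}\cdots\HH_{i_n}X
\end{equation}
is an isomorphism for $X=\BK_\lambda\otimes V$, where $\lambda\in\Lambda^+$ and $V$ is a $G$-module. This follows from (F5) and Lemma \ref{lem:Dem}. By the dual of (F1), each $\Inj(\mu)$ is a direct limit of such modules. So \eqref{eq:w0} is always an isomorphism. In particular we recover the vanishing of $R^j\Ind$ for $j>|\Delta^+|$.

For $\mu=w\lambda$ put $P(\mu)=P_{\le w}(\lambda)$. This module has socle $\BK_\mu$, so its weights lie in $\mu+Q^+$. Let $Q(\mu)$ be its largest submodule with no weight in $W\lambda\setminus\{\mu\}$. If $w$ is the shortest element with $w\lambda=\mu$, then
\[
Q(\mu)=\Ker(P_{\le w}(\lambda)\to P_{<w}(\lambda)).
\]
Define $\check Q(\mu)$ by $\check Q(\mu)^*=Q(-\mu)$. It has head $\BK_\mu$, and its other weights are shorter than $\mu$.

We have $R\Ind(\HH_iX\otimes Y)\simeq R\Ind(X\otimes\HH_iY)$, since both sides are obtained by derived induction from $P_i$ to $G$ of $R\Ind_iX\otimes R\Ind_iY$. Choose a reduced expression $w=s_{i_1}\cdots s_{i_n}$ and put $\HH^w=\HH_{i_n}\cdots\HH_{i_1}$. Since $P(w\lambda)=\HH_{i_1}\cdots\HH_{i_n}\BK_\lambda$, we obtain
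\begin{equation}\label{eq:move}
R\Ind(Y\otimes P(w\lambda))\simeq R\Ind(\HH^wY\otimes\BK_\lambda),
\end{equation}
naturally in $Y$. The same holds with the factors in the opposite order, and with $H^*(B,-)$ in place of $R\Ind$.

\begin{lemma}\label{lem:Ext}
\begin{itemize}
\item[\rm(i)] Let $Y$ be a finite-dimensional $B$-module whose weights have length $\le|\mu|$. Then $H^j(B,Y\otimes P(\mu))=H^j(B,P(\mu)\otimes Y)=0$ for $j>0$. If the lengths are $<|\mu|$, this holds for $j=0$ as well.
\item[\rm(ii)] $\Ext_B^j(\check Q(\eta),P(\mu))=0$ for $j>0$ and all $\eta,\mu\in\Lambda$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Write $\mu=w\lambda$. By (F4), $\Ind_i$ does not increase the maximal length of a weight, and $R^1\Ind_i$ decreases it. Hence the weights of $H^a(\HH^wY)$ have length $\le|\lambda|$. The inequality is strict if $a>0$, or if it is strict for $Y$. On the other hand, suppose that $H^b(B,\BK_{\eta+\lambda})\ne0$. By \eqref{eq:Bcoh} we have $-\eta\in\lambda+Q^+$, so $|\eta|\ge|\lambda|$, with strict inequality if $b>0$. Now apply \eqref{eq:move} and the hypercohomology spectral sequence.

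(ii) The group in question is $H^j(B,P(\mu)\otimes Q(-\eta))$. If $|\eta|\le|\mu|$, apply (i). Otherwise let $\lambda\in W(-\eta)$ be dominant. By (i), $H^*(B,P(\mu)\otimes P_\Omega(\lambda))=0$ whenever $\Omega$ has a greatest element. By (F6) there are exact sequences
\[
0\to P_{\Omega\cup\Omega'}(\lambda)\to P_\Omega(\lambda)\oplus P_{\Omega'}(\lambda)\to P_{\Omega\cap\Omega'}(\lambda)\to0 .
\]
So the vanishing holds for every $\Omega$ by induction on its size. It then holds for $Q(-\eta)$.
\end{proof}

\subsection{A filtration of $\FB$}
Fix a total order $\preceq$ on $\Lambda$ such that $\eta\prec\mu$ whenever
\[
|\eta|<|\mu|,\qquad\text{or}\qquad|\eta|=|\mu|\ \text{ and }\ \eta-\mu\in Q^+\setminus\{0\}.
\]
The weights of $P(\mu)$ and of $\check Q(\mu)$ are $\preceq\mu$. Let $C_{\preceq\mu}\subset\FB$ be spanned by the coefficients of the $B$-modules with weights $\preceq\mu$. Equivalently, it is the largest submodule for the second action with such weights. Define $C_{\prec\mu}$ similarly. The map
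\[
\theta_\mu:\FB\to\Inj(-\mu)\otimes\Inj(\mu),\qquad\theta_\mu(f)(y\otimes y')=f(S(y)1_\mu y'),
\]
respects both actions. For $q=1$ the next statement is due to van der Kallen \cite{vdK}.

\begin{proposition}\label{prop:filt}
$\theta_\mu$ induces an isomorphism $C_{\preceq\mu}/C_{\prec\mu}\simeq Q(-\mu)\otimes P(\mu)$.
\end{proposition}
\begin{proof}
We have $\theta_\mu(f)=0$ exactly when $\mu$ is not a weight of the module generated by $f$ under the second action. So the kernel of $\theta_\mu$ on $C_{\preceq\mu}$ is $C_{\prec\mu}$.

By Lemma \ref{lem:Ext} (i), $P(\mu)$ is the largest submodule of $\Inj(\mu)$ whose weights have length $\le|\mu|$. Hence the image lies in $P(-\mu)\otimes P(\mu)$. If $-\eta\neq-\mu$ is an extremal weight of $P(-\mu)$, then $\eta\succ\mu$. So the image lies in $Q(-\mu)\otimes P(\mu)$.

From now on we use only the second action. Let $Y$ be the cokernel of $C_{\preceq\mu}/C_{\prec\mu}\to Q(-\mu)\otimes P(\mu)$. The coefficients of $\check Q(\mu)$ show that $Y_\mu=0$. If $Y\ne0$, there is therefore a non-zero map $\check Q(\eta)\to\BK_\eta\to Y$ with $\eta\prec\mu$.

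The module $C_{\preceq\mu}$ is injective among the modules with weights $\preceq\mu$. Moreover $\Ext^2_B(\check Q(\eta),C_{\prec\mu})=0$, by induction on $\mu$ and Lemma \ref{lem:Ext} (ii). Hence $\Ext^1_B(\check Q(\eta),C_{\preceq\mu}/C_{\prec\mu})=0$. So our map lifts, and we obtain a non-zero map $\check Q(\eta)\to P(\mu)$. Its image contains the socle $\BK_\mu$. This is impossible, since $\mu$ is not a weight of $\check Q(\eta)$.
\end{proof}

\subsection{Induction of the graded pieces}
For $w\in W$ put
\[
J(w)=\{j\in I\mid ws_j>w\},\qquad\rho_w=\sum_{j\in J(w)}\varpi_j,\qquad\xi_w=w\rho_w .
\]
The map $(w,\kappa)\mapsto\mu=w(\kappa+\rho_w)$ is a bijection $W\times\Lambda^+\to\Lambda$. Indeed, $\lambda=\kappa+\rho_w$ is the dominant conjugate of $\mu$, and $w$ is the longest element with $w\lambda=\mu$.

\begin{proposition}\label{prop:piece}
Let $w,\kappa,\lambda,\mu$ be as above.
\begin{itemize}
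\item[\rm(i)] $R\Ind(Q(-\mu)\otimes P(\mu))\simeq A(\kappa^*)\otimes A(\kappa)$.
\item[\rm(ii)] The natural map $A(\lambda^*)\otimes A(\lambda)\to\Ind(P(-\mu)\otimes P(\mu))$ is bijective.
\end{itemize}
\end{proposition}
\begin{proof}
The shortest element taking $\lambda^*$ to $-\mu$ is $ww_0$. By Lemma \ref{lem:Dem} we have $\HH^wP(-\mu)=A(\lambda^*)$. Hence \eqref{eq:move} allows us to replace $P(-\mu)$ by $A(\lambda^*)$ in (ii). Then (ii) follows from the tensor identity, since $\Ind P(\mu)=A(\lambda)$ by \eqref{eq:w0}.

Lemma \ref{lem:Dem} also gives $\HH^wP_{<ww_0}(\lambda^*)=P_\Omega(\lambda^*)$, where
\[
\Omega=\{x^{-1}y\mid x\le w,\ y<ww_0\}.
\]
Consequently $\HH^wQ(-\mu)=K_\Omega(\lambda^*)$. Let $W'$ be generated by the $s_j$ with $j\notin J(w)$. We claim that
\[
\Omega=W\setminus W'w_0 .
\]
We have $zw_0\in\Omega$ if and only if $xz>w$ for some $x\le w$. This fails for $z\in W'$, because $\{x\mid x\le w\}$ is stable under right multiplication by $W'$. It holds for $z=s_j$ with $j\in J(w)$, as we may take $x=w$. Every $z\notin W'$ lies above such an $s_j$, and $\Omega$ is closed downwards. This proves the claim.

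Let $c$ be a lowest weight vector of $A(\rho_w^*)$; its weight is $-\rho_w$. By Lemma \ref{lem:inj}, $A(\kappa^*)c$ is a $B$-submodule of $A(\lambda^*)$ isomorphic to $A(\kappa^*)\otimes\BK_{-\rho_w}$. If $y\lambda^*$ is one of its weights, then $y\rho_w^*=w_0\rho_w^*$, that is, $y\in W'w_0$. Hence $A(\kappa^*)c\subset K_\Omega(\lambda^*)$.

By (F6) the dimensions of these two spaces do not depend on $\BK$. So we may check that they are equal when $\BK=\BC$ and $q^{1/\ell_0}\mapsto1$. In that case $K_\Omega(\lambda^*)$ consists of the sections of a line bundle on the flag manifold which vanish on the Schubert divisors indexed by $s_jw_0$ for $j\in J(w)$. The sum of these divisors is the divisor of $c$, so such a section is divisible by $c$.

Therefore $\HH^wQ(-\mu)\simeq A(\kappa^*)\otimes\BK_{-\rho_w}$. Now \eqref{eq:move} and (F5) give
\[
R\Ind(Q(-\mu)\otimes P(\mu))\simeq R\Ind(A(\kappa^*)\otimes\BK_\kappa)=A(\kappa^*)\otimes A(\kappa).\qedhere
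\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:ind}}
The weights $-\xi_w$ form Steinberg's basis of $\BZ[\Lambda]$ over $\BZ[\Lambda]^W$ \cite{St}. Hence
\[
F^0\otimes_ZF=\bigoplus_{w\in W}\chi_{\xi_w}\otimes F .
\]
Put $\Pi(w,\mu)=\{\kappa\in\Lambda^+\mid w(\kappa+\rho_w)\preceq\mu\}$. This set is closed downwards, since lowering $\kappa$ within $\Lambda^+$ shortens $\kappa+\rho_w$. Define
\[
C'_{\preceq\mu}=\bigoplus_{w\in W}\chi_{\xi_w}\otimes F_{\Pi(w,\mu)},
\]
and define $C'_{\prec\mu}$ similarly. If $\mu=w(\kappa+\rho_w)$, then $C'_{\preceq\mu}/C'_{\prec\mu}\simeq A(\kappa^*)\otimes A(\kappa)$ by (F3).

We first check that $C'_{\preceq\mu}$ maps into $C_{\preceq\mu}$. It is enough to show that $w(\eta+\rho_w)\preceq w(\kappa+\rho_w)$ for $\kappa\in\Lambda^+$ and $\eta\in W\kappa$. We have
\[
|\kappa+\rho_w|^2-|\eta+\rho_w|^2=2(\kappa-\eta,\rho_w)\ge0 .
\]
If equality holds, then $\kappa-\eta$ is a sum of roots $\alpha_j$ with $j\notin J(w)$. In that case $w(\eta-\kappa)\in Q^+$, as required.

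Now fix $\mu=w(\kappa+\rho_w)$. By Proposition \ref{prop:filt} we obtain a map
\[
g:(A(\kappa^*)\otimes\BK_{-\xi_w})\otimes(\BK_{\xi_w}\otimes A(\kappa))\to Q(-\mu)\otimes P(\mu)
\]
which respects both actions of $B$. It is non-zero on the diagonal coefficient of $v_{w\kappa}$. A map into $\Inj(-\mu)\otimes\Inj(\mu)$ respecting both actions is determined by its restriction to the space of weight $(-\mu,\mu)$. For the source of $g$ that space is one-dimensional. So $g$ is the only non-zero map of this kind, up to a scalar.

Let $p\in A(\rho_w)$ and $p^*\in A(\rho_w^*)$ be extremal vectors of weights $\xi_w$ and $-\xi_w$. The multiplication map $A(\rho_w)\otimes A(\kappa)\to P(\mu)$ kills $K_{\le w}(\rho_w)\otimes A(\kappa)$, because this submodule does not have the weight $\mu$. So it factors through $P(\xi_w)\otimes A(\kappa)$, and $p$ spans the socle of $P(\xi_w)$. The same argument applies to $A(\kappa^*)\otimes A(\rho_w^*)\to P(-\mu)$. By uniqueness, $g(a\otimes b)$ is the image of $ap^*\otimes pb$, up to a fixed non-zero scalar.

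Let $\sum_k p_k^*\otimes p_k$ be a non-zero $G$-invariant in $A(\rho_w^*)\otimes A(\rho_w)$. It corresponds to a map $\jmath$, so all its extremal components are non-zero. The zero weight space of $P(-\xi_w)\otimes P(\xi_w)$ is spanned by $p^*\otimes p$. Therefore $g$ is, up to a non-zero scalar, the composite of the $G$-homomorphism
\[
m:A(\kappa^*)\otimes A(\kappa)\to A(\lambda^*)\otimes A(\lambda),\qquad a\otimes b\mapsto\sum_kap_k^*\otimes p_kb,
\]
with the projection to $P(-\mu)\otimes P(\mu)$.

Order the terms of $m$ by the weight of the first factor. The lowest term multiplies the first factor by a lowest weight vector and the second by a highest weight vector. Hence $m$ is injective by Lemma \ref{lem:inj}. By Proposition \ref{prop:piece} (ii), the map adjoint to $g$ is injective. By Proposition \ref{prop:piece} (i) and equality of dimensions, it is an isomorphism
\[
C'_{\preceq\mu}/C'_{\prec\mu}\simeq R\Ind(C_{\preceq\mu}/C_{\prec\mu}).
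\]
Induction on $\mu$ gives $C'_{\preceq\mu}\simeq R\Ind C_{\preceq\mu}$. Passing to the direct limit proves Theorem \ref{thm:ind}.\qed

\section{Quantized flag manifolds}
\subsection{Quasi-coherent sheaves}
The algebras $F$ and $A$ are noetherian. Indeed, by (F2) and (F3) they are generated by finitely many matrix coefficients. By the formula for $\CR$, these commute up to non-zero scalars and lower terms. So the argument of Brown and Goodearl \cite[I.8.17--18]{BG} applies over any $\BK$.

In this section $B$ acts on $F$ and $\FB$ by the first action. Let $\CC$ be the category of left $F$-modules $N$ with a $B$-module structure such that
\[
y(fn)=\sum(fS(y_{(1)}))(y_{(0)}n).
\]
If $X$ is a $B$-module and $N\in\CC$, then $X\otimes N\in\CC$. The exact functor $X\mapsto X\otimes F$ is left adjoint to the forgetful functor, and $H^j(B,X\otimes F)=R^j\Ind X$. Define graded $A$-modules
\[
p_*N=\bigoplus_\lambda(\BK_\lambda\otimes N)^B,\qquad
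E(X)=p_*(X\otimes F)=\bigoplus_\lambda\Ind(\BK_\lambda\otimes X).
\]
Thus $E(\BK_\eta)=A[\eta]$, and $E(X\otimes V)=E(X)\otimes V$ for a $G$-module $V$. The left adjoint of $p_*$ is $p^*=F\otimes_A(\bullet)$.

The following is due to Backelin and Kremnizer \cite{BK1}, building on \cite{AZ}. We include a proof which covers every $\BK$ and $\zeta$.

\begin{proposition}\label{prop:Hopf}
We have $H^j(B,N)=0$ for $N\in\CC$ and $j>|\Delta^+|$. The functor $p^*$ induces an equivalence $\CM(A)\simeq\CC$.
\end{proposition}
\begin{proof}
The action map splits the $B$-homomorphism $N\to N\otimes F$, $n\mapsto n\otimes1$. So $H^j(B,N)$ is a summand of $R^j\Ind N$, which gives the first assertion.

By (F1) and the tensor identity, the objects $\BK_\lambda\otimes F$ generate $\CC$. By the Gabriel-Popescu theorem, $p^*$ is exact and identifies $\CC$ with the quotient by its kernel. It remains to show that $p^*K=0$ exactly when $K$ is torsion. We may assume $K=A/\mathfrak a$ for a graded left ideal $\mathfrak a$.

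For $\lambda\in\Lambda^+$ we have $FA(\lambda)=F$, because $\Delta A(\lambda)\subset A(\lambda)\otimes F$ and $\sum S^{-1}(\varphi_{(1)})\varphi_{(0)}=\epsilon(\varphi)$. So $p^*$ kills torsion modules.

Conversely, suppose that $F\mathfrak a=F$. Finitely many homogeneous elements of $\mathfrak a$ then give an epimorphism $\bigoplus_k\BK_{-\nu_k}\otimes F\to F$, whose kernel is finitely generated. For finitely generated $N\in\CC$ we have $H^j(B,\BK_\lambda\otimes N)=0$ for $j>0$ and large $\lambda$. This follows from (F5) by descending induction on $j$. Applying it to the kernel gives $\mathfrak a(\lambda)=A(\lambda)$ for large $\lambda$.
\end{proof}

We identify $\CM(A)$ with $\CC$. Then $N[\lambda]=\BK_\lambda\otimes N$ and $H^j(N)=H^j(B,N)$. In particular $\Gamma$ has finite cohomological dimension, and each $H^j$ commutes with direct limits. The functor $\omega^*E$ is exact, and
\begin{equation}\label{eq:coh}
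R\Gamma(\omega^*E(X))=R\Ind X,\qquad\Ext^j(\omega^*E(X),N)=\Ext^j_B(X,N).
\end{equation}

\subsection{Equivariant subsheaves and bounded complexes}
\begin{lemma}\label{lem:sub}
Let $K\subset E(X)$ be a graded $A$-submodule stable under $G$. Let $X'\subset X$ be spanned by the values $s(1)$ for $s\in K$. Then $\omega^*K=\omega^*E(X')$.
\end{lemma}
\begin{proof}
We must show that $FK=X'\otimes F$. We have $K\subset X'\otimes F$, since $s(u)=(us)(1)$. If $s=\sum x\otimes f\in K$, then $\sum(x\otimes f_{(0)})\otimes f_{(1)}\in K\otimes F$. Hence $FK$ contains $\sum x\otimes S^{-1}(f_{(1)})f_{(0)}=s(1)\otimes1$.
\end{proof}

\begin{lemma}\label{lem:bdd}
Let $N$ be a complex in $\CM(A)$. If $R\Gamma(N[\nu])$ has bounded cohomology for each $\nu\in\Lambda$, then so does $N$.
\end{lemma}
\begin{proof}
Put $n=|\Delta^+|$. Choose an exact sequence
\[
0\to K\to L_n\to\cdots\to L_0\to\FB\to0
\]
in $\CC$, in which each $L_a$ is a finite sum of objects $\BK_\nu\otimes F$. Let $\Xi$ be the finite set of weights $\nu$ that occur. By Proposition \ref{prop:Hopf}, $\Ext_B^j(\BK_\eta,K)=0$ for $j>n$ and all $\eta$. So $K$ has injective dimension $\le n$ as a $B$-module. Hence $\FB$ is a direct summand of $L_\bullet$ in the derived category of $B$-modules.

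As a complex of $B$-modules, $N\otimes\BK_\nu\otimes F$ is a direct sum of copies of $N[\nu]$. Indeed, $N\otimes\BK_\nu\simeq\BK_\nu\otimes N$, and the $F$-module structure of $N$ trivializes $N\otimes V$ for every $G$-module $V$.

If $N$ is bounded, its $j$-th cohomology object is $H^j(B,N\otimes\FB)$. This is a summand of $H^j(B,N\otimes L_\bullet)$. It therefore vanishes provided that $R^i\Gamma(N[\nu])=0$ for $\nu\in\Xi$ and $j\le i\le j+n$. Since $\Gamma$ has finite cohomological dimension, this implication extends to unbounded $N$ by truncation.
\end{proof}

\section{$D$-modules}
\subsection{$q$-differential operators}
Let $\Sigma_\BA\simeq\BA[\Lambda]$ be the span of the $\sigma_\mu$. Let $\Sigma^{\rm ev}_\BA$ be the span of the elements
\[
z^\mu=q^{2(\rho,\mu)}\sigma_{2\mu}.
\]
A twist $t$ defines a homomorphism $\Sigma_\BA\to\BK$, which sends $z^\mu$ to $\tau(\mu)$. The action $w\circ\sigma_\mu=q^{(w\mu-\mu,\rho)}\sigma_{w\mu}$ of $W$ permutes the $z^\mu$. In $D$ we have $\partial_{\iota(\tr_V)}=\sum_\mu\dim V_\mu\,z^\mu$.

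The ring $D_\BA$ is spanned by the products $\ell_\varphi\partial_u\sigma_\mu$. Let $D^f_\BA$ be spanned by those with $u\in U^f_\BA$. By \eqref{eq:iota} it is stable under multiplication by $\ell_\varphi$ and $\sigma_\mu$ on either side. It is a $G$-module under $\ad(u)d=\sum\partial_{u_{(0)}}d\,\partial_{S(u_{(1)})}$, being a quotient of $A_\BA\otimes F_{\BA,\ad}\otimes\Sigma_\BA$.

The rings $U$ and $D$ are noetherian. To see this, note that $D$ is a quotient of the smash product $A\otimes U\otimes\Sigma$. Give $U$ the filtration of De Concini and Kac \cite{DK}, which compares PBW monomials first by total height. The associated graded ring of the smash product is then an iterated skew polynomial and skew Laurent extension of $A$. An object of $\CM_t(D)$ is called \emph{coherent} if it comes from a finitely generated module.

Consider the right $D_\BA$-module
\[
T_\BA=\epsilon\circ D_\BA\subset\Hom_\BF(A_\BF,\BF).
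\]
We have $\epsilon\ell_\varphi=\epsilon(\varphi)\epsilon$, $\epsilon\partial_{k_\mu}=\epsilon\sigma_\mu$ and $\epsilon\partial_{f_i}=0$. Hence $x\otimes\sigma\mapsto\epsilon\partial_x\sigma$ maps $U^+_\BA\otimes\Sigma_\BA$ onto $T_\BA$. This map is injective, as one sees by restricting to $A_\BF(\xi)$ for all large $\xi$. So $T_\BA$ is the universal right Verma module, and $T_t=T_\BA\otimes_{\Sigma_\BA}\BK_t$ is the right Verma module with highest weight $t$. We let $B$ act on $m\in T_\BA$ by
\[
(ym)|_{A_\BF(\xi)}=\sum\chi_\xi(y_{(0)})\,m\,\partial_{S(y_{(1)})} .
\]
Then $\epsilon\partial_x$ has weight $\gamma$ for $x\in U^+_\gamma$, and $y\in U^{L,-}$ acts by $m\mapsto m\partial_{S(y)}$. The map $d\mapsto\epsilon d$ is a $B$-homomorphism $D_\BA^f(\lambda)\to\BA_\lambda\otimes T_\BA$. The next lemma shows in particular that this action preserves $T_\BA$.

\begin{lemma}\label{lem:T}
The rule $\bar f\mapsto\epsilon\partial_{\iota(f)}$ defines a $B$-homomorphism $\FB_{\BA,\ad}\to T_\BA$ which turns left multiplication by $\chi_\mu$ into $\sigma_{2\mu}$. It induces an isomorphism $\Sigma_\BA\otimes_{F_\BA^0}\FB_{\BA,\ad}\simeq T_\BA$.
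\end{lemma}
\begin{proof}
Only the components of $\iota(f)$ with $\delta=0$ in \eqref{eq:even} contribute to $\epsilon\partial_{\iota(f)}$. They are given by the forms $y\mapsto f(1_\mu y)$, which together constitute $\bar f$. Thus the rule is well defined, and it maps $\Inj(\mu)$ bijectively onto $\epsilon\partial_{U_\BA^+}\sigma_{2\mu}$ by $g\mapsto\epsilon\partial_{l^+(g)}\sigma_\mu$. It is equivariant because $\iota$ is. Finally, $l^+(\chi_\nu g)=k_\nu l^+(g)$.
\end{proof}

The directness in the next lemma is proved by another method in \cite{T6}.

\begin{lemma}\label{lem:D}
We have $D_\BA=\bigoplus_{a\in\Lambda/2\Lambda}\bigcup_{\nu\in a}D^f_\BA\partial_{k_\nu}$, and the unions are directed.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:U} only the directness of the sum is in question. Suppose that $\sum_\nu d_\nu\partial_{k_\nu}=0$, where $d_\nu\in D^f_\BA$ and the $\nu$ are distinct modulo $2\Lambda$. We may assume that all the $d_\nu$ have the same weight $\eta$. Fix $i$, and put $q_i=q^{(\alpha_i,\alpha_i)/2}$ and $a_\nu=(\eta-\nu,\alpha_i^\vee)$. Take $m$ such that $\ad(e_i)^{m+1}d_\nu=0$ for all $\nu$. For $n\ge m$ we have
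\[
\partial_{e_i}^nd_\nu\partial_{k_\nu}
=\sum_{j=0}^m\binom nj_{q_i^2}q_i^{(n-j)a_\nu}(\ad(e_i^j)d_\nu)\,\partial_{k_\nu}\partial_{e_i}^{n-j}
=p_\nu(q_i^n)\,\partial_{e_i}^{n-m},
\]
where $p_\nu(x)\in x^{a_\nu}D_\BF[x^2]$ and $p_\nu(1)=d_\nu\partial_{k_\nu}\partial_{e_i}^m$.

Right multiplication by $\partial_{e_i}$ is injective on $D_\BF$, because $\partial_{e_i}$ acts injectively on the faithful module $T_\BF$. Hence $\sum_\nu p_\nu=0$. Taking the even and odd parts and putting $x=1$, we see that the relation splits according to the parity of $(\nu,\alpha_i^\vee)$. Doing this for every $i$ gives $d_\nu=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} (i)}
The maps $d\mapsto\epsilon d$ induce a homomorphism $D^f\to E(T)$ of graded left $A$-modules and right $\Sigma$-modules.

\begin{proposition}\label{prop:Df}
This homomorphism induces isomorphisms $\omega^*D^f\simeq\omega^*E(T)$ and $\omega^*D^f_t\simeq\omega^*E(T_t)$, where $D_t^f=D^f\otimes_\Sigma\BK_t$.
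\end{proposition}
\begin{proof}
The definition of $E$ makes sense over $\BA$, and there $D^f_\BA\to E(T_\BA)$ is injective. Indeed, its kernel is graded and ad-stable. So the images of its elements span a graded $U_\BF$-submodule of $A_\BF$ killed by $\epsilon$, and such a submodule is zero.

Put $V_\BA=F_{\BA,\ad}\otimes\Sigma_\BA$, and let $Y_\BA$ be the kernel of the surjection $V_\BA\to T_\BA$ given by Lemma \ref{lem:T}. The map $E(V_\BA)=A_\BA\otimes V_\BA\to E(T_\BA)$ has image $D^f_\BA$ and kernel $E(Y_\BA)$. Hence $D^f=E(V)/K$, where $K$ is the image of $\BK\otimes_\BA E(Y_\BA)$.

Since $T_\BA$ is $\BA$-free, $Y=\BK\otimes_\BA Y_\BA$ is the kernel of $V\to T$. By (F1) over $\BA$, the values at $1$ of the elements of $K$ span $Y$. So $\omega^*K=\omega^*E(Y)$ by Lemma \ref{lem:sub}. Both assertions now follow from the exactness of $\omega^*E$.
\end{proof}

By \eqref{eq:coh}, Lemma \ref{lem:T} and Theorem \ref{thm:ind} we get
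\[
R\Gamma(\omega^*D^f)=R\Ind T=\Sigma\otimes_ZF .
\]
Since $T$ is free over $\Sigma$, the Koszul resolution of $\BK_t$ gives
\[
R\Gamma(\omega^*D^f_t)=R\Ind T_t=\BK_t\otimes^L_\Sigma(\Sigma\otimes_ZF).
\]
The left side lies in degrees $\ge0$ and the right side in degrees $\le0$. So both equal $\BK_t\otimes_ZF$.

By Lemmas \ref{lem:U} and \ref{lem:D}, $U$ is a sum of direct limits of copies of $U^f\simeq F$, and $D$ is the corresponding sum of direct limits of copies of $D^f$. In both cases the transition maps are right multiplications by the elements $k_{-2\lambda}$. Since $H^j$ commutes with direct limits, Theorem \ref{thm:main} (i) follows.\qed

\subsection{Induced $D$-modules}
Let $\tA=A\otimes\Sigma$ be the algebra with $\sigma_\mu\varphi=\zeta^{(\mu,\lambda)}\varphi\sigma_\mu$ for $\varphi\in A(\lambda)$. It maps to $D$. Given $t$, a graded $A$-module $K$ becomes an $\tA$-module by letting $\sigma_\mu$ act on $K(\xi)$ by $t(\mu)\zeta^{(\mu,\xi)}$.

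\begin{proposition}\label{prop:flat}
The functor $K\mapsto D\otimes_\tA K$ induces an exact functor $\CM(A)\to\CM_t(D)$, which is left adjoint to the forgetful functor.
\end{proposition}
\begin{proof}
Call a graded $(A,\tA)$-bimodule $Y$ \emph{good} if $\omega^*\Tor_j^\tA(Y,K)=0$ for $j>0$ and all $K$, and also for $j=0$ when $K$ is torsion. It suffices to show that $D$ is good, since the evident adjunction then descends to the quotient categories.

The bimodules $\tA[\gamma]$ are good. Goodness is preserved by extensions, by direct limits, and by twisting the left action with a graded automorphism. It is not affected by bimodule maps whose kernel and cokernel are torsion as left modules. Since $D_\BA^f\partial_{k_\nu}=\partial_{k_\nu}D_\BA^f$, Lemma \ref{lem:D} reduces us to showing that $D^f$ is good.

The $B$-homomorphisms $T\otimes A(\lambda)\to\BK_\lambda\otimes T$, $m\otimes\varphi\mapsto m\ell_\varphi$, make $E(T)$ a bimodule, and $D^f\to E(T)$ is a bimodule map. By Proposition \ref{prop:Df} it is enough to treat $E(T)$.

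Filter $T$ by the height of its weights. For $x\in U^+_\gamma$ we have
\[
\epsilon\partial_x\ell_\varphi=\sum\epsilon(x_{(0)}\varphi)\,\epsilon\partial_{x_{(1)}},
\]
and $\Delta(x)$ is $k_\gamma\otimes x$ plus terms whose second factor has smaller height. So the filtration is stable under $B$ and $\tA$, and
\[
(\epsilon\partial_x\sigma_{-\gamma})\ell_\varphi\equiv\epsilon(\varphi)\,\epsilon\partial_x\sigma_{-\gamma}
\]
modulo lower terms. The graded pieces are thus sums of copies of $\BK_\gamma\otimes\epsilon\Sigma$. We have $E(\BK_\gamma\otimes\epsilon\Sigma)=\tA[\gamma]$ as bimodules. Since $E$ is exact up to torsion, $E(T)$ is good.
\end{proof}

It follows that $\omega_*$, $\Gamma$ and their derived functors are the same whether they are formed in $\CM_t(D)$ or in $\CM(A)$. For a $B$-module $X$ put
\[
\CI_t(X)=\omega^*(D\otimes_\tA E(X)).
\]
This functor is exact. The objects $\CI_t(\BK_\eta)$ generate $\CM_t(D)$, and $\CI_t(V)=\omega^*D_t\otimes V$ for a $G$-module $V$. By \eqref{eq:coh},
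\begin{equation}\label{eq:adj}
\Ext^j(\CI_t(X),N)=\Ext^j_B(X,N),\qquad R\Hom(\CI_t(\BK_\eta),N)=R\Gamma(N[-\eta]).
\end{equation}

\subsection{Verma modules}\label{ss:Verma}
Let $V$ be a finite-dimensional $G$-module. For a right $U$-module $M$ we let $U$ act on $M\otimes V$ by
\[
u*(m\otimes v)=\sum mS(u_{(0)})\otimes u_{(1)}v .
\]
On $T_t\otimes V$, the elements of $U^-$ act in the same way as they do in the tensor product of $B$-modules. By triangularity, $x\otimes v\mapsto x*(\epsilon\otimes v)$ is a bijection $U^+\otimes V\to T_t\otimes V$. For a $B$-submodule $X\subset V$ we obtain a $U$-submodule
\[
\Phi(X)=U^+*(\epsilon\otimes X)\subset T_t\otimes V .
\]

Fix a total order on $\Lambda$ which refines the dominance order. It gives $B$-submodules $V_{\le\eta}$ and $V_{<\eta}$ of $V$. For $V=V(\nu)$ or $A(\nu)$, the filtration $\Phi(V_{\le\eta})$ is defined over $\Sigma_\BA$ and has free subquotients. It is therefore also stable under the divided powers of the $f_i$. The subquotient $\Phi(V_{\le\eta})/\Phi(V_{<\eta})$ is a sum of $\dim V_\eta$ copies of $T_{t\zeta^{-\eta}}$, with the $B$-weights shifted by $\eta$.

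Let $V'$ be another finite-dimensional $G$-module. A $B$-homomorphism $\phi:V\to T_t\otimes V'$ gives a morphism
\[
\omega^*E(V)\to\omega^*E(T_t\otimes V')=\omega^*D^f_t\otimes V'\to\CI_t(V').
\]
By adjunction we obtain $\tilde\phi:\CI_t(V)\to\CI_t(V')$, depending linearly on $\phi$. If $\phi=\epsilon\otimes g$ for a $G$-homomorphism $g$, then $\tilde\phi=\CI_t(g)$.

\begin{lemma}\label{lem:transfer}
Let $X\subset V$ and $X'\subset V'$ be $B$-submodules with $\phi(X)\subset\Phi(X')$. Then $\tilde\phi$ maps $\CI_t(X)$ into $\CI_t(X')$.
\end{lemma}
\begin{proof}
Let $K$ be the image of $D^f\otimes_\tA E(X')$ in $E(T_t\otimes V')$. It is $G$-stable, and $\omega^*K$ maps into $\CI_t(X')$. The values at $1$ of its elements span the image of
\[
T\otimes_\tA E(X')\to T\otimes_\tA E(V')=T_t\otimes V' .
\]
This image contains $\epsilon\otimes X'$ by (F1). It is stable under $U$, because $u*(m\otimes s)=\sum m\partial_{S(u_{(0)})}\otimes u_{(1)}s$ for $s\in E(V')$. So it contains $\Phi(X')$, and hence $\phi(X)$. Now apply Lemma \ref{lem:sub}.
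\end{proof}

The next two propositions replace the usual separation by central characters.

\begin{proposition}\label{prop:sep}
Let $t$ be regular and $\nu\in\Lambda^+$. Let scalars $a_\eta\in\BK$ be given for $\eta\in W\nu$. Then there is a morphism $\CI_t(V(\nu))\to\CI_t(A(\nu))$ which respects the filtrations by weights, and which induces $a_\eta\CI_t(\jmath)$ on the subquotient of weight $\eta$ for each $\eta\in W\nu$.
\end{proposition}
\begin{proof}
Put $\CE=\Hom_G(V_\BA(\nu),U_\BA^f\otimes A_\BA(\nu))$. Let $\phi\in\CE$, and write $\phi(v)=\sum u_k\otimes v_k$. For each right $U_\BA$-module $M$ we obtain a map
\[
\phi_M:M\otimes V_\BA(\nu)\to M\otimes A_\BA(\nu),\qquad m\otimes v\mapsto\sum mu_k\otimes v_k .
\]
It is natural in $M$, and it commutes with $*$ because $\phi$ is equivariant. For $M=T_\BA$ it preserves the $B$-weights, hence the filtrations $\Phi$. On the subquotient of an extremal weight $\eta$ it is $h_\eta(\phi)\jmath$, for some $h_\eta(\phi)\in\Sigma_\BA$.

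We first show that
\begin{equation}\label{eq:W}
h_{w\eta}(\phi)=w\circ h_\eta(\phi)\qquad(w\in W).
\end{equation}
Work over $\BF$, where $V(\nu)=A(\nu)$. Let $\xi$ be large and put $w\circ\xi=w(\xi+\rho)-\rho$. The Verma module $T_{q^{w\circ\xi}}$ embeds in $T_{q^\xi}$. In $T_{q^\xi}\otimes V(\nu)$, the part with the central character of $\xi-\eta$ is $T_{q^{\xi-\eta}}$. On it $\phi$ acts by the value of $h_\eta(\phi)$ at $q^\xi$. The corresponding part of the submodule $T_{q^{w\circ\xi}}\otimes V(\nu)$ is $T_{q^{w\circ\xi-w\eta}}$. On it $\phi$ acts by the value of $h_{w\eta}(\phi)$ at $q^{w\circ\xi}$. So these values agree for all large $\xi$, which gives \eqref{eq:W}.

Next let $\eta_0=w_0\nu$. We show that
\begin{equation}\label{eq:onto}
h_{\eta_0}(\CE)=(\Sigma^{\rm ev}_\BA)^{W_{\eta_0}}.
\end{equation}
Let $\iota(f)$ be the coefficient of $v_{\eta_0}$ in $\phi(v_{\eta_0})$. Since $\eta_0$ is the lowest weight, we have $h_{\eta_0}(\phi)=\sum_\mu f(1_\mu)\sigma_{2\mu}$. Together with \eqref{eq:W} this gives one inclusion.

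For the other inclusion fix $\lambda\in\Lambda^+$, and consider those $\phi$ with values in $\iota(F_{\BA,\le\lambda})\otimes A_\BA(\nu)$. By (F2) and (F3) they surject onto
\begin{align*}
&\Hom_G(V_\BA(\nu),A_\BA(\lambda^*)\otimes A_\BA(\lambda)\otimes A_\BA(\nu))\\
&\qquad=\Hom_G(V_\BA(\lambda)\otimes V_\BA(\nu),A_\BA(\lambda)\otimes A_\BA(\nu)).
\end{align*}
Let $\psi$ be the image of $\phi$. For $\mu\in W\lambda$, the scalar $f(1_\mu)$ is a unit times the diagonal coefficient of $\psi$ at $v_\mu\otimes v_{\eta_0}$. Every other $\mu$ with $f(1_\mu)\ne0$ is shorter than $\lambda$. By Lemma \ref{lem:PRV} and \eqref{eq:W}, we can choose $\phi$ so that $h_{\eta_0}(\phi)$ is a prescribed $W_{\eta_0}$-orbit sum of elements $z^\mu$ with $\mu\in W\lambda$, plus orbit sums for shorter weights. Induction on the length proves \eqref{eq:onto}.

By \eqref{eq:W}, the value of $h_{w\eta_0}(\phi)$ at $\tau$ is the value of $h_{\eta_0}(\phi)$ at $w^{-1}\tau$. Since $t$ is regular, the points $w^{-1}\tau$ for $w\in W/W_{\eta_0}$ lie in distinct $W_{\eta_0}$-orbits. So by \eqref{eq:onto} there is $\phi\in\BK\otimes_\BA\CE$ such that $h_\eta(\phi)$ has the value $a_\eta$ for each $\eta\in W\nu$.

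Let $\phi':V(\nu)\to T_t\otimes A(\nu)$ be the $B$-homomorphism $v\mapsto\phi_{T_t}(\epsilon\otimes v)$. Apply Lemma \ref{lem:transfer} to $\phi'$ and to $\phi'-a_\eta(\epsilon\otimes\jmath)$. This shows that $\tilde\phi'$ has the required properties.
\end{proof}

\begin{proposition}\label{prop:split}
Let $t$ be dominant, $\nu\in\Lambda^+$ and $t'=t\zeta^\nu$. Then the epimorphism $\CI_{t'}(V(\nu))\to\CI_{t'}(\BK_\nu)$ splits.
\end{proposition}
\begin{proof}
Put $V=V(\nu)$. Call a vector in a $B$-module \emph{singular} if it is killed by all $f_i^{(n)}$ with $n>0$. It suffices to find a singular vector $s\in T_{t'}\otimes V$ of weight $\nu$ with $s\equiv\epsilon\otimes v_\nu$ modulo $\Phi(V_{<\nu})$. Indeed, let $\phi:V\to T_{t'}\otimes V$ kill $V_{<\nu}$ and send $v_\nu$ to $s$. By Lemma \ref{lem:transfer}, $\tilde\phi$ kills $\CI_{t'}(V_{<\nu})$ and induces the identity on the quotient.

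We first replace $\BK$ by the fraction field of $\Sigma_\BA$, and $t$ by the tautological twist $\mu\mapsto\sigma_\mu$. Over this field such a vector $s$ exists, because the top subquotient has a central character different from those of the other subquotients. The ring $\Sigma_\BA$ is factorial. We shall show that every height one prime $\Gp$ at which $s$ has a pole contains $z^\alpha q^{n(\alpha,\alpha)}-1$ for some $\alpha\in\Delta^+$ and $n>0$. It then follows that $s$ can be specialized to any dominant twist.

Work over the residue field at $\Gp$, with its tautological twist $t_\Gp$. The leading coefficient of $s$ at $\Gp$ is a non-zero singular vector of weight $\nu$ in $\Phi(V_{<\nu})$. Hence, for some $\gamma\in Q^+\setminus\{0\}$, the module $T_{t_\Gp q^\gamma}$ has a non-zero singular vector of weight $\gamma$.

Suppose that $\Gp\cap\BA\ne0$. Then $\Gp=(\Gp\cap\BA)\Sigma_\BA$. Clearing denominators and using Lemma \ref{lem:T}, we obtain a non-zero singular vector $g\in\FB_{\ad}$ of weight $\gamma$ over the residue field of $\Gp\cap\BA$. Choose $\lambda$ maximal such that $y\mapsto g(y1_\lambda)$ is non-zero. For $y\in U^{L,-}_{-\gamma}$, maximality gives
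\[
(\ad(y)g)(1_\lambda)=\sum g(S(y_{(0)})1_\lambda y_{(1)})=q^{-(\gamma,\lambda)}g(S(y)1_\lambda).
\]
The right side is non-zero for some $y$. This is a contradiction.

So the residue field at $\Gp$ contains $\BF$, and its transcendence degree over $\BF$ is one less than the rank of $\Lambda$. Our singular vector is a highest weight vector of weight $t_\Gp$ for the right action of $U$. Comparing central characters, we find $w\in W$ such that
\[
\tau_\Gp(w^{-1}\mu-\mu)=q^{2(\gamma,\mu)}\qquad(\mu\in\Lambda).
\]
Since $\gamma\ne0$, we have $w\ne1$. By the transcendence degree, $w-1$ has rank one. Thus $w=s_\alpha$ with $\alpha\in\Delta^+$. Taking $\mu$ orthogonal to $\alpha$ gives $\gamma=n\alpha$ with $n\in\BZ_{>0}$. Taking $\mu$ with $(\mu,\alpha^\vee)=1$ gives $\tau_\Gp(\alpha)q^{n(\alpha,\alpha)}=1$.
\end{proof}

\section{Beilinson-Bernstein correspondence}
\subsection{The derived equivalence}
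Assume that $t$ is regular. We work first in the unbounded derived category of $\CM_t(D)$. The objects $\CI_t(\BK_\eta)$ are compact, by \eqref{eq:adj} and Proposition \ref{prop:Hopf}. They generate this category, since they generate $\CM_t(D)$.

\begin{proposition}\label{prop:gen}
If $R\Gamma(N)=0$, then $N=0$.
\end{proposition}
\begin{proof}
Put $h(X)=\bigoplus_j\Ext^j(\CI_t(X),N)$. Then $h(V)=0$ for every finite-dimensional $G$-module $V$. It suffices to show that $h(\BK_\eta)=0$ for all $\eta$, and we use induction on $|\eta|$.

Let $\nu\in\Lambda^+$, and assume the assertion for all weights shorter than $\nu$. Suppose that $h(\BK_\eta)\ne0$ for some $\eta\in W\nu$, and take the first such $\eta$ in the order of \S\ref{ss:Verma}. Choose a morphism $\phi$ as in Proposition \ref{prop:sep}, with $a_\eta=1$ and all the other scalars zero.

The map $\jmath$ is bijective in the extremal weights, and $h$ kills the other weights. So $\jmath$ induces an isomorphism on $h$ of every subquotient of the filtrations. Thus $h(\jmath)^{-1}h(\phi)$ acts on $h$ of the subquotients of $A(\nu)$, compatibly with the long exact sequences. It is the identity on $h(A(\nu)_{\le\eta})=h(\BK_\eta)$, and it is nilpotent on $h(A(\nu)/A(\nu)_{\le\eta})$. But the connecting map between these two spaces is bijective, since $h(A(\nu))=0$. This is a contradiction.
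\end{proof}

Thus $\omega^*D_t$ is a compact generator. By Theorem \ref{thm:main} (i) it has no higher self-extensions, and its endomorphism ring is $U_t^{\rm op}$. By derived Morita theory \cite{Ke}, $R\Gamma_t$ is an equivalence of the unbounded derived categories. Its inverse is $\omega^*(D_t\otimes^L_{U_t}\bullet)$.

The functor $R\Gamma_t$ preserves boundedness. Conversely, suppose that $R\Gamma_t(N)$ is bounded. Each $\CI_t(\BK_\eta)$ is compact, so it lies in the thick subcategory generated by $\omega^*D_t$. Hence each $R\Gamma(N[-\eta])$ is bounded, and $N$ is bounded by Lemma \ref{lem:bdd}.

A coherent object has a resolution by finite sums of the $\CI_t(\BK_\eta)$, and these correspond to perfect complexes. Since $\Gamma$ has finite cohomological dimension and $U_t$ is noetherian, the cohomology of a coherent object is finitely generated. In the other direction, a finitely generated $U_t$-module has a resolution by free modules of finite rank. So its image has coherent cohomology. This proves all the assertions of Theorem \ref{thm:main} (ii) for regular $t$.

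\subsection{Exactness}
Assume that $t$ is dominant. Let $N\in\CM_t(D)$ and $j>0$. For $\nu\in\Lambda^+$ we have $N[\nu]\in\CM_{t\zeta^\nu}(D)$. By Proposition \ref{prop:split} and \eqref{eq:adj}, the map
\[
H^j(N)=\Ext_B^j(\BK_0,N)\to\Ext^j_B(\BK_{-\nu}\otimes V(\nu),N)
\]
is injective. Any class on the left vanishes after pulling back along some epimorphism $X\to\BK_0$. By (F1), the map $\BK_{-\nu}\otimes V(\nu)\to\BK_0$ factors through $X$ for large $\nu$. Hence $H^j(N)=0$.

This proves Theorem \ref{thm:main} (iii). Together with (ii), it shows that $\Gamma_t$ is an equivalence when $t$ is regular and dominant.

\subsection{Necessity of the conditions}
For $\lambda\in\Lambda^+$ let $c_\lambda\in A(\lambda)_\lambda$ satisfy $\epsilon(c_\lambda)=1$. On $A_\BA(\lambda)\otimes A_\BA(\mu)$ the multiplication $m$ satisfies $m\CR^\vee=q^{-(\lambda,\mu)}m$. Indeed, both sides are $G$-homomorphisms to $A_\BA(\lambda+\mu)$, and they agree in the highest weight. As in \cite{T0,T6}, this gives two expressions for right multiplication by $c_\lambda$:
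\[
\ell_{c_\lambda}\partial_{k_\lambda}\sigma_{-\lambda}=\sum_r\ell_{y_rc_\lambda}\partial_{x_r}\partial_{k_{-\lambda}}\sigma_\lambda .
\]
The first expression shows that $c_\lambda$ is normal in $A$. The equality has the following consequence. If $N\in\CM_t(D)$, and $v\in\Gamma(N)$ is killed by $U_\gamma^+$ for all $\gamma\ne0$, then
\begin{equation}\label{eq:hw}
c_\lambda(k_{2\lambda}-t(2\lambda))v=0\quad\text{in }\omega_*N .
\end{equation}

Let $\bigstar$ denote the restricted dual with respect to the grading by $Q^+$. Transposing the action on $T$ makes
\[
N_t=\bigoplus_{\xi\in\Lambda}(T_{t\zeta^\xi})^\bigstar
\]
a graded left $D$-module, which defines an object $\omega^*N_t$ of $\CM_t(D)$. The operator $\ell_{c_\lambda}$ rescales each vector $\epsilon\partial_x\sigma_\mu$ with $x$ homogeneous. So it acts bijectively on $N_t$. Thus $N_t$ is a module over the localization of $A$ at the elements $c_\lambda$. This localization is flat and kills torsion modules. Therefore $R\omega_*(\omega^*N_t)=N_t$, and in particular $R\Gamma(\omega^*N_t)=T_t^\bigstar$.

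\begin{proposition}\label{prop:reg}
If $R\Gamma_t$ or $\Gamma_t$ is an equivalence, then $t$ is regular.
\end{proposition}
\begin{proof}
Let $C$ be the local ring at $t$ of the finite-dimensional algebra $\Sigma\otimes_Z\BK_t$. The $U_t$-module $(T\otimes_\Sigma C)^\bigstar$ is an iterated extension of copies of $T_t^\bigstar$. By the hypothesis it equals $\Gamma(N)$, where $N$ is an iterated extension of copies of $\omega^*N_t$. Each $c_\lambda$ then acts injectively on $\omega_*N$.

The subspace $(\epsilon\otimes C)^*$ of $\Gamma(N)$ is killed by $U^+_\gamma$ for $\gamma\neq0$, and $k_\mu$ acts on it as $\sigma_\mu\in C$. By \eqref{eq:hw} we get $\sigma_{2\lambda}=t(2\lambda)$ in $C$. Since $\Sigma$ is free over $\Sigma^{\rm ev}$, the local ring of $\Sigma^{\rm ev}\otimes_Z\BK_t$ at $\tau$ embeds in $C$. So that local ring is $\BK$. The algebra $\Sigma^{\rm ev}\otimes_Z\BK_t$ has dimension $|W|$, and $W$ permutes its points transitively. Hence $|W\tau|=|W|$.
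\end{proof}

\begin{proposition}\label{prop:dom}
If $\Gamma_t$ is an equivalence, then $t$ is dominant.
\end{proposition}
\begin{proof}
Suppose that $\tau(\alpha)\zeta^{n(\alpha,\alpha)}=1$ with $\alpha\in\Delta^+$ and $n>0$. Put $t'=t\zeta^{n\alpha}$. Then $\tau'=s_\alpha\tau$, and $\tau'\ne\tau$ by Proposition \ref{prop:reg}. So the left Verma module $Uv$ with highest weight $t'$ is a $U_t$-module. Write $Uv=\Gamma(N)$. Since $\Gamma_t$ is an equivalence, $N=\omega^*(Dv)$, where $Dv\subset\omega_*N$.

By \eqref{eq:hw} we have $c_\lambda v=0$ for some $\lambda$. It follows that every element of $Dv$ is killed by a power of $c_\lambda$. To see this, use the normality of $c_\lambda$ and the relation
\[
\ell_\varphi\partial_u=\sum\partial_{u_{(1)}}\ell_{S^{-1}(u_{(0)})\varphi},
\]
and note that for fixed $u\in U$ the Leibniz rule gives $u(c_\lambda^m)\in Ac_\lambda$ for large $m$. Consequently no subobject of $N$ has a non-zero morphism to $\omega^*N_t$.

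On the other hand, $U^-_{-n\alpha}v$ contains a non-zero vector $v'$ killed by $U_\gamma^+$ for all $\gamma\ne0$. At the generic points of the hypersurface $z^\alpha=q^{n(\alpha,\alpha)}$ in ${\rm Spec}\,\Sigma_\BA$, which lie over $\BF$, this follows from the determinant formula \cite[Proposition 1.9]{DK}. The condition is closed, so it holds at the point $t'$ of this hypersurface.

The vector $v'$ has weight $t$. Hence the graded highest weight module $Uv'\subset\Gamma(N)$ has a non-zero map to $T_t^\bigstar=\Gamma(\omega^*N_t)$. This is a contradiction.
\end{proof}

Propositions \ref{prop:reg} and \ref{prop:dom} complete the proof of Theorem \ref{thm:main}.

\begin{thebibliography}{99}
\bibitem{APW} H. H. Andersen, P. Polo, K. Wen, {\it Representations of quantum algebras}, Invent. Math. {\bf104} (1991), 1--59.
\bibitem{AZ} M. Artin, J. J. Zhang, {\it Noncommutative projective schemes}, Adv. Math. {\bf109} (1994), 228--287.
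\bibitem{BK1} E. Backelin, K. Kremnizer, {\it Quantum flag varieties, equivariant quantum $\mathcal D$-modules, and localization of quantum groups}, Adv. Math. {\bf203} (2006), 408--429.
\bibitem{BK2} E. Backelin, K. Kremnizer, {\it Localization for quantum groups at a root of unity}, J. Amer. Math. Soc. {\bf21} (2008), 1001--1018.
\bibitem{BK3} E. Backelin, K. Kremnizer, {\it Global quantum differential operators on quantum flag manifolds, theorems of Duflo and Kostant}, arXiv:1106.4343.
\bibitem{BB} A. Beilinson, J. Bernstein, {\it Localisation de $\Gg$-modules}, C. R. Acad. Sci. Paris {\bf292} (1981), 15--18.
\bibitem{BMR} R. Bezrukavnikov, I. Mirkovi\'c, D. Rumynin, {\it Localization of modules for a semisimple Lie algebra in prime characteristic}, Ann. of Math. {\bf167} (2008), 945--991.
\bibitem{BG} K. A. Brown, K. R. Goodearl, {\it Lectures on algebraic quantum groups}, Birkh\"auser, 2002.
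\bibitem{DK} C. De Concini, V. G. Kac, {\it Representations of quantum groups at roots of $1$}, Progr. Math. {\bf92}, Birkh\"auser, 1990, 471--506.
\bibitem{DP} C. De Concini, C. Procesi, {\it Quantum groups}, Lecture Notes in Math. {\bf1565}, Springer, 1993, 31--140.
\bibitem{IM} U. N. Iyer, T. C. McCune, {\it Quantum differential operators on $K[x]$}, arXiv:math/0010041.
\bibitem{J} A. Joseph, {\it Quantum groups and their primitive ideals}, Springer, 1995.
\bibitem{vdK} W. van der Kallen, {\it Longest weight vectors and excellent filtrations}, Math. Z. {\bf201} (1989), 19--31.
\bibitem{Kas1} M. Kashiwara, {\it The crystal base and Littelmann's refined Demazure character formula}, Duke Math. J. {\bf71} (1993), 839--858.
\bibitem{Kas2} M. Kashiwara, {\it Similarity of crystal bases}, Contemp. Math. {\bf194} (1996), 177--186.
\bibitem{Ke} B. Keller, {\it Deriving DG categories}, Ann. Sci. \'Ecole Norm. Sup. {\bf27} (1994), 63--102.
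\bibitem{Ku} S. Kumar, {\it A refinement of the PRV conjecture}, Invent. Math. {\bf97} (1989), 305--311.
\bibitem{Li} P. Littelmann, {\it A Littlewood-Richardson rule for symmetrizable Kac-Moody algebras}, Invent. Math. {\bf116} (1994), 329--346.
\bibitem{LTV} I. Losev, A. Tsymbaliuk, T. Vu, {\it On De Concini-Kac forms of quantum groups}, arXiv:2601.06696.
\bibitem{LR} V. A. Lunts, A. L. Rosenberg, {\it Localization for quantum groups}, Selecta Math. {\bf5} (1999), 123--159.
\bibitem{L} G. Lusztig, {\it Introduction to quantum groups}, Birkh\"auser, 1993.
\bibitem{L2} G. Lusztig, {\it Study of a $\BZ$-form of the coordinate ring of a reductive group}, J. Amer. Math. Soc. {\bf22} (2009), 739--769.
\bibitem{RH} S. Ryom-Hansen, {\it A $q$-analogue of Kempf's vanishing theorem}, Mosc. Math. J. {\bf3} (2003), 173--187; arXiv:0905.0236.
\bibitem{SvdK} A. Samokhin, W. van der Kallen, {\it Highest weight category structures on $rep(B)$ and full exceptional collections on generalized flag varieties over $\BZ$}, arXiv:2407.13653.
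\bibitem{St} R. Steinberg, {\it On a theorem of Pittie}, Topology {\bf14} (1975), 173--177.
\bibitem{T0} T. Tanisaki, {\it The Beilinson-Bernstein correspondence for quantized enveloping algebras}, Math. Z. {\bf250} (2005), 299--361; arXiv:math/0309349.
\bibitem{T2} T. Tanisaki, {\it Differential operators on quantized flag manifolds at roots of unity II}, Nagoya Math. J. {\bf214} (2014), 1--52; arXiv:1101.5848.
\bibitem{T3} T. Tanisaki, {\it Differential operators on quantized flag manifolds at roots of unity III}, Adv. Math. {\bf392} (2021); arXiv:2006.11491.
\bibitem{T4} T. Tanisaki, {\it Quantized flag manifolds and non-restricted modules over quantum groups at roots of unity}, arXiv:2109.03319.
\bibitem{T5} T. Tanisaki, {\it The Koszul complex and a certain induced module for a quantum group}, Int. Math. Res. Not. (2024), no. 11, 9376--9410; arXiv:2212.12625.
\bibitem{T6} T. Tanisaki, {\it The ring of differential operators on a quantized flag manifold}, arXiv:2407.15052.
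\bibitem{Vu} T. Vu, {\it Quantum Harish-Chandra bimodules at roots of unity and affine Hecke category}, arXiv:2606.26331.
\bibitem{W} D. Woodcock, {\it Schur algebras and global bases: new proofs of old vanishing theorems}, J. Algebra {\bf191} (1997), 331--370.
\end{thebibliography}
\end{document}
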